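\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cal}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ci}{\mathcal C^\infty}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\DeclareMathOperator{\ke}{Ker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\title[Equivalence of real analytic maps and spaces]{Local and global equivalence of real analytic maps and spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

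\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a $\Ci$ manifold (Hausdorff, second countable, without boundary). The word \emph{analytic} stands for \emph{real analytic}. Analytic structures on $M$ are always assumed to be compatible with its $\Ci$ structure.

\begin{defn}
A {\bf pair} $(f,\Cal I)$ on $M$ consists of a $\Ci$ map $f:M\to\R^p$ and a sheaf of ideals $\Cal I\subseteq\Ci_M$. An {\bf equivalence} from $(f,\Cal I)$ to a pair $(g,\Cal J)$ on a manifold $N$ is a $\Ci$ diffeomorphism $\tau:M\to N$ with
\[
g\circ\tau=f\quad\text{and}\quad\tau^*\Cal J=\Cal I .
\]
A pair $(f,\Cal I)$ on an analytic manifold is called {\bf analytic} if $f$ is analytic and $\Cal I$ is generated, near each point, by finitely many analytic functions. A pair is called {\bf locally analytic} if each point has a neighborhood on which the pair is equivalent to an analytic pair.
\end{defn}

For $\Cal I=0$ this is the right equivalence of maps. For $f=0$ it is the ambient equivalence of closed subspaces, reduced or not. Approximation will refer to the Whitney topology (Section \ref{not}).

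\begin{thm}\label{unique}
Every equivalence between two analytic pairs can be approximated by analytic equivalences. In particular, two analytic maps which are $\Ci$ right equivalent are analytically right equivalent.
\end{thm}

Nothing is assumed about the singularities, and the manifolds need not be compact. If $f=0$ and $\Cal I=0$, this is the uniqueness of the analytic structure of a manifold, due to H. Whitney, C. B. Morrey and H. Grauert \cite{W2,Mo,Gr}. For germs at a point, the passage from $\Ci$ to analytic equivalence follows from M. Artin's approximation theorem \cite{A}. But that theorem has no global version for arbitrary equations (Remark \ref{noartin}).

Global results have been obtained under restrictions on the singularities; see M. Shiota's memoir \cite{Sh1} and his list of relations between the various equivalences \cite{Sh2}. The closest result I know is due to G. Fichou and M. Shiota \cite{FS}: $\Ci$ right equivalent analytic functions \emph{with only normal crossing singularities} are analytically right equivalent. To my knowledge the general case has been open, also for functions.

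The question which $\Ci$ maps can be made analytic by a diffeomorphism is the main subject of \cite{Sh1}. We prove that there are only local obstructions.

\begin{thm}\label{exist}
Let $(f,\Cal I)$ be a locally analytic pair on an analytic manifold $M$. Then there are $\Ci$ diffeomorphisms $\varphi$ of $M$, arbitrarily close to the identity, such that $(f\circ\varphi,\varphi^*\Cal I)$ is analytic.
\end{thm}

So the analytic classification of analytic pairs coincides with the $\Ci$ classification of locally analytic pairs. This contains the following version of the Whitney--Morrey--Grauert theorem for singular spaces.

\begin{cor}\label{spaces}
{\em (i)} Two closed analytic subspaces of Euclidean spaces which are $\Ci$ diffeomorphic are analytically isomorphic.

{\em (ii)} Let $X$ be a closed subset of an analytic manifold $M$ which, near each of its points, is mapped onto a coherent analytic set by some $\Ci$ chart of $M$. Then some $\Ci$ diffeomorphism of $M$ maps $X$ onto a coherent analytic subset of $M$.
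\end{cor}

In Theorem \ref{unique} one cannot pass from $\Ci$ to $\Cal C^k$ with $k<\infty$, not even for locally analytically equivalent functions (Theorem \ref{counter}). Nor can one admit diffeomorphisms of the target: Shiota has found analytic germs $(\R^2,0)\to(\R^4,0)$ which are $\Ci$ but not analytically left-right equivalent \cite{Sh3}.

The idea of the proof comes from J. Leiterer's theorem that $\Ci$ similar holomorphic matrices on a Stein space are holomorphically similar \cite{L}. There, the solutions over a point form a coset of a stabilizer group, and these groups degenerate along an analytic set. At each point, a $\Ci$ solution has the value of a holomorphic solution. This is enough to apply the Oka principle of O. Forster and K. J. Ramspott \cite{FR}. On curves, Leiterer works with sections which are kept fixed near the degeneracy set.

In our problem the stabilizers are infinite dimensional, and the theorem of \cite{FR} does not apply. We therefore replace values by jets. Along any given analytic set, the stabilizers force the equation for the jets to be regular outside a smaller analytic set (Section \ref{jets}). We then solve the equation by induction over these sets, keeping the solution fixed to high order along the smaller one (Section \ref{core}). This induction is modelled on Artin's proof in \cite{A}, and it uses J.-C. Tougeron's form of the implicit function theorem \cite{To}.

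\section{Notations}\label{not}

$\Cal O$ denotes the sheaf of real valued analytic functions, $\gm_a$ the maximal ideal of $\Cal O_a$, and $O=\R\{x_1,\dots,x_n\}$ the stalk at $0\in\R^n$. Analytic functions are tacitly extended to complex neighborhoods. A vector valued map is said to belong to an ideal if its components do.

An ideal of $O$ defines, by a choice of generators, a coherent sheaf of ideals in a real or complex neighborhood of $0$. We denote this sheaf by the same letter. By coherence, finitely many inclusions between sums, products and quotients of such ideals remain true in a neighborhood of $0$.

A basic neighborhood in the {\bf Whitney topology} is given by a locally finite family of compact sets $K_i$ in charts, and by bounds $\varepsilon_i>0$ for the derivatives of order $\le k_i$ on $K_i$. The $k_i$ may be unbounded. (In \cite{I} this is called the very-strong topology.) The diffeomorphisms form an open set, and their composition is continuous. The words \emph{small} and \emph{close} refer to this topology.

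We use the following known results.

\begin{itemize}
\item[(G)] (Grauert, Cartan \cite{Gr,C}) An analytic manifold embeds as a closed submanifold in some $\R^m$. Coherent sheaves on it extend to a Stein neighborhood in its complexification, and they satisfy Theorems A and B.
\item[(W)] (Whitney \cite[Lemma 6]{W1}) Every $\Ci$ function on $\R^m$ can be approximated by analytic functions. The proof, by Gaussian convolutions, applies without change to functions with values in a Hilbert space. By (G), the same holds on analytic manifolds, and $\Ci$ diffeomorphisms between such manifolds can be approximated by analytic ones.
\item[(M)] (Malgrange \cite[Ch. VI]{Ma}) Let $H$ be an analytic $q\times l$ matrix on an open set $U\subseteq\R^n$. Then $H\,\Ci(U)^l$ consists of all maps whose Taylor series at each $a\in U$ lies in $H\,\R[[x-a]]^l$. In particular it is closed in the Fr\'echet space $\Ci(U)^q$. Moreover, $\Ci_a$ is faithfully flat over $\Cal O_a$.
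\item[(A)] (Artin \cite{A}) A formal solution $y(x)$ of an analytic system $F(x,y)=0$ agrees to any given order with a convergent solution.
\item[(F)] (Frisch \cite{Fr}) The ring of germs of analytic functions along a compact cube in $\R^n$ is Noetherian.
\end{itemize}

By (M), the ideals $\Cal I$ of analytic pairs correspond bijectively to the coherent ideals $\Cal I\cap\Cal O$.

\section{Approximation and division}

The lemmas of this section are of a known type; for the first one compare A. Tognoli \cite{Tg}. We include proofs, since we need them for the topology just defined.

\begin{lem}\label{dense}
Let $\Cal M$ be a coherent subsheaf of the sheaf of sections of an analytic vector bundle over $M$. Then every global section of $\Ci\!\cdot\Cal M$ can be approximated by global sections of $\Cal M$.
\end{lem}

\begin{proof}
We may assume that $\Cal M\subseteq\Cal O^q$. By (G), there are global sections $s_1,s_2,\dots$ of $\Cal M$ which generate each stalk and are holomorphic on a common complex neighborhood of $M$. After multiplying them by constants, we may assume that $\sum|s_j|$ converges locally uniformly there. Then $(s_j)$ is an analytic map with values in $(\ell^2)^q$.

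By a partition of unity, the given section is a locally finite sum $\sum\varphi_js_j$ with $\Ci$ coefficients. Approximate $(\varphi_j):M\to\ell^2$ by an analytic map $(\psi_j)$. Then $s=\sum\psi_js_j$ is analytic and close to the given section. For each $a\in M$ and each $k$, the $k$-jet of $s$ at $a$ is a limit of $k$-jets of elements of $\Cal M_a$. Hence $s\in\Cal M_a+\gm_a^{k+1}\Cal O_a^q$ for all $k$, and $s\in\Cal M_a$ by Krull's intersection theorem.
\end{proof}

\begin{lem}\label{div}
Let $H$ be an analytic $q\times l$ matrix on an open set $\Omega\subseteq\R^n$, let $\Cal N\subseteq\Cal O$ be a coherent ideal on $\Omega$, and let $\Cal V$ be an open neighborhood of $0$ in $\Ci(\Omega)^l$. Then every sufficiently small section $E$ of $H(\Ci\!\cdot\Cal N)^{\oplus l}$ is of the form $E=He$, where $e\in\Cal V$ belongs to $\Ci\!\cdot\Cal N$. If $E$ is analytic, $e$ can be chosen analytic and in $\Cal N$.
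\end{lem}

\begin{proof}
Take a locally finite covering by open sets $U_i\Subset\Omega$ such that $\Cal N^{\oplus l}$ is generated on $U_i$ by the columns of an analytic matrix $P_i$. Let $\chi_i$ be a subordinate partition of unity with compact supports. By (M) and the open mapping theorem, $E=HP_ic_i$ on $U_i$, where $c_i$ satisfies any prescribed $\Cal C^k$ bound on the support of $\chi_i$, provided that $E$ is small enough in some $\Cal C^{k'}$ norm on a compact part of $U_i$. So $e=\sum\chi_iP_ic_i$ proves the first claim.

If $E$ is analytic, faithful flatness and Theorem B give an analytic solution $e_0$ which belongs to $\Cal N$. Let $\Cal K$ be the kernel of $H$ on $\Cal N^{\oplus l}$. By flatness, $e-e_0$ is a section of $\Ci\!\cdot\Cal K$. Approximate it by a section of $\Cal K$ (Lemma \ref{dense}) and add $e_0$.
\end{proof}

\begin{lem}\label{test}
Let $\Cal P\subseteq\Cal O$ be an ideal generated by finitely many analytic functions on an open set $\Omega\subseteq\R^n$. Then there is a closed and discrete set $A_0\subseteq\Omega$ such that every analytic function on $\Omega$ whose germs at the points of $A_0$ belong to $\Cal P$ is a section of $\Cal P$.
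\end{lem}

\begin{proof}
Cover $\Omega$ by a locally finite family of compact cubes. Let $K$ be one of them, $R$ the ring of germs along $K$, and $P\subseteq R$ the ideal generated by the given functions. The maximal ideals of $R$ are the points of $K$. By (F), $R/P$ has finitely many associated primes. For each of them choose a point $a\in K$ whose maximal ideal contains it.

The localization of $R$ at $a$ has the same completion as $\Cal O_a$, so $\Cal O_a$ is faithfully flat over it. Hence, if $\psi\in R$ belongs to $\Cal P_a$ at all chosen points, the annihilator of $\psi$ in $R/P$ lies in no associated prime. This means that $\psi\in P$. Let $A_0$ be the set of the points chosen for all cubes.
\end{proof}

\section{Jets of equivalences}\label{jets}

In this section we fix an analytic germ $f$ at $0\in\R^n$ with values in $\R^p$, and a prime ideal $\gp\subseteq O$. Let $\Sigma$ be the \emph{complex} zero set of $\gp$ near $0$. We choose it as the union of an irreducible set $\Sigma_1$ and its conjugate, and so small that $\gp$ generates the full ideal sheaf of $\Sigma$.

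For $k\in\N$, let $V$ be the space of polynomial maps $v(u)$ from $\C^n$ to $\C^n$ of degree $\le k$, with its monomial basis. We write $[\,\cdot\,]_k$ for the Taylor polynomial of order $k$ at $u=0$. For an analytic map $h$ with values in $\R^p$, put
\[
\Phi_h(x,v)=\big[h(x+u+v(u))-f(x+u)\big]_k,\qquad
L_h(x)v=\big[dh(x+u)\,v(u)\big]_k .
\]
Thus $\Phi_h(x,v)=0$ says that $v$ is the $k$-jet at $x$ of a displacement which transforms $h$ into $f$ up to order $k$. By Taylor's formula,
\begin{equation}\label{taylor}
\Phi_h(x,v)=\Phi_h(x,0)+L_h(x)v+Q_h(x,v)(v,v),
\end{equation}
where $Q_h(x,v)$ is a bilinear map which depends analytically on $(x,v)$.

The first lemma is a finite order analogue of the smoothness of isosingular loci; see \cite{E,HM}. It is the place where the stabilizers enter.

\begin{lem}\label{orbit}
For each sufficiently large $k$ there are $\rho\in\N$ and $\delta_0\in O\setminus\gp$, divisible by a $\rho\times\rho$ minor $\Delta$ of $L_f$, with the following property. If $x\in\Sigma$ and $\delta_0(x)\ne0$, then $\rk L_f(x)=\rho$, and there is a holomorphic map germ into $\{v\in V\mid\Phi_f(x,v)=0\}$, sending $0$ to $0$, whose differential at $0$ has image $\ke L_f(x)$.
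\end{lem}

\begin{proof}
Let $X_1,\dots,X_l$ generate the kernel of $df:O^n\to O^p$. We may assume that they generate the sheaf of holomorphic vector fields annihilating $f$ on a neighborhood of $\Sigma$. Clearly $[X_i(x+u)]_k\in\ke L_f(x)$. Consider the condition
\begin{equation}\label{values}
v(0)\in\operatorname{span}\big(X_1(x),\dots,X_l(x)\big)\quad\text{for all}\quad v\in\ke L_f(x).
\end{equation}
With $V_0=\{v\in V\mid v(0)=0\}$, it is equivalent to
\begin{equation}\label{ranks}
n-\rk L_f(x)+\rk\big(L_f(x)\vert_{V_0}\big)=\rk\big(X_1(x),\dots,X_l(x)\big),
\end{equation}
because the left side is the dimension of the space of the values $v(0)$.

For each $k$, choose in each of these three matrices a minor of maximal size among those not in $\gp$. Let $\delta_0$ be the product of the three minors. Then the three ranks are constant on $\Sigma\setminus\{\delta_0=0\}$. By Baire's theorem there is a point $x\in\Sigma_1$ at which $\delta_0(x)\ne0$ for all $k$.

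Apply the Artin--Rees lemma to the image of $df$ at this point. It shows that, for large $k$ and $v\in\ke L_f(x)$, we have $df\cdot v=df\cdot v_1$ with a holomorphic vector field $v_1$ vanishing at $x$. Then $v-v_1$ annihilates $f$, which proves \eqref{values} at $x$. By \eqref{ranks}, condition \eqref{values} then holds on all of $\Sigma\setminus\{\delta_0=0\}$.

Now let $x$ be any point of this set. For small $\lambda\in\C^l$, the time one map $\varphi_\lambda$ of $\sum\lambda_iX_i$ preserves $f$. For $y\in V_0\cap\ke L_f(x)$, the flow $\psi^y_t$ of the vector field $y(u)$ fixes $u=0$, and $\frac{d}{dt}f(x+\psi^y_t(u))$ vanishes to order $>k$ at $u=0$. Therefore
\[
(\lambda,y)\longmapsto\big[\varphi_\lambda\big(x+\psi_1^y(u)\big)-x-u\big]_k
\]
takes its values in $\{\Phi_f(x,\cdot)=0\}$. Its differential at $0$ is $\sum\lambda_i[X_i(x+u)]_k+y$. By \eqref{values}, the image of this differential is $\ke L_f(x)$.
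\end{proof}

Fix such a $k$. Write $V=V'\oplus V''$, where $V'$ corresponds to the columns of $\Delta$. Denote by $\Phi'_h$, $L'_h$, $Q'_h$ the $\rho$ components which correspond to the rows of $\Delta$. If $\delta\in O$ is a multiple of $\delta_0$, Cramer's rule gives a matrix $\Lambda$ over $O$ with
\begin{equation}\label{cramer}
\Lambda L'_fv=\delta v\quad\text{for all}\quad v\in V'.
\end{equation}
It is invertible where $\delta\ne0$.

\begin{lem}\label{basin}
For each multiple $\delta$ of $\delta_0$ there is $c>0$ such that, for all $x\in\Sigma$ near $0$ and all $s\in V$ with $|s|<c|\delta(x)|^2$,
\[
\Phi'_f(x,s)=0\quad\Longrightarrow\quad\Phi_f(x,s)=0 .
\]
\end{lem}

\begin{proof}
We may assume that $\delta(x)\neq0$. Write $s=s'+s''$. Since $\Phi_f(x,0)=0$, the equation $\Phi'_f(x,s)=0$ is equivalent to
\[
s'=-\delta(x)^{-1}\Lambda(x)\big(L'_f(x)s''+Q'_f(x,s)(s,s)\big).
\]
Near $0$, the maps $\delta$, $\Lambda$, $L_f$, $Q_f$ and their derivatives are bounded. So there is $\varepsilon>0$, independent of $x$, such that for $|s''|<\varepsilon^2|\delta(x)|^2$ the right side is a contraction of the ball $|s'|\le\varepsilon|\delta(x)|$. Hence the solutions in this range form the graph of a holomorphic map $s'(s'')$ on a ball.

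Since $\rk L_f(x)=\rho$, the space $\ke L_f(x)$ projects isomorphically onto $V''$. Therefore the image of the map from Lemma \ref{orbit} contains a nonempty open part of this graph. By the identity theorem, $\Phi_f(x,\cdot)$ vanishes on the whole graph. Take $c=\varepsilon^2$, with $\varepsilon$ so small that $\varepsilon|\delta|\le1$.
\end{proof}

A family of jets along $\Sigma$ need not consist of the jets of a single map. The next lemma overcomes this.

\begin{lem}\label{realize}
There is $\delta_1\in O\setminus\gp$ such that, for each multiple $\delta$ of $\delta_1$, there is a linear differential operator $D$ of order $\le k$, with coefficients in $O$, which has the following property on all open sets $\Omega$ in a neighborhood of $0\in\R^n$.

Let $h:\Omega\to\R^p$ and $w:\Omega\to V$ be analytic, with $w$ real and small, and put
\[
v=\delta^{3k+1}w,\qquad\eta=\delta\,Dw:\Omega\to\R^n .
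\]
If $\Phi_h(x,v(x))$ belongs to $\gp$, then $h\circ(\id+\eta)-f$ belongs to $\gp^{k+1}$ at all points of $\Sigma\setminus\{\delta=0\}$ in a complex neighborhood of $\Omega$.
\end{lem}

\begin{proof}
Let $t_1,\dots,t_d\in\gp$ be a regular system of parameters of $O_\gp$. As $\Sigma$ is generically smooth, the matrix $(\partial_jt_i)$ has rank $d$ modulo $\gp$. So Hensel's lemma in the Artinian ring $O_\gp/\gp^{k+1}O_\gp$ gives $r=(r_1,\dots,r_n)$ with $r_j\in\gp O_\gp$ and
\begin{equation}\label{hensel}
\sum_{|\beta|\le k}\frac{\partial^\beta t_i}{\beta!}(-r)^\beta\in\gp^{k+1}O_\gp,\qquad 1\le i\le d.
\end{equation}
Let $\delta_1\notin\gp$ be a common denominator for the relations $r_j\in\gp O_\gp$, $\gp\subseteq(t_1,\dots,t_d)O_\gp$ and \eqref{hensel}. Write $v(x)(u)=\sum v_\alpha(x)u^\alpha$, and define
\[
\eta=\sum_{|\alpha|,|\beta|\le k}\frac{\partial^\beta v_\alpha}{\beta!}(-r)^\beta r^\alpha .
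\]
Since $\partial^\beta v_\alpha$ is divisible by $\delta^{2k+1}$ and $\delta r$ is analytic, $\eta$ is of the form $\delta\,Dw$.

Let $z\in\Sigma$ be near $\Omega$, with $\delta(z)\ne0$. We compute with holomorphic germs at $z$, modulo $\gp^{k+1}$. The map $\pi(x)=x-r(x)$ is holomorphic at $z$ and fixes $z$. For each germ $\varphi$, Taylor's formula gives
\[
\varphi\circ\pi\equiv\sum_{|\beta|\le k}\frac{\partial^\beta\varphi}{\beta!}(-r)^\beta .
\]
Hence $\eta\equiv v(\pi)(r)$. By \eqref{hensel} also $t_i\circ\pi\equiv0$, so that $\varphi\circ\pi\equiv0$ for all $\varphi\in\gp$.

By hypothesis, the Taylor coefficients of order $\le k$ in $u$ of
\[
h\big(y+u+v(y)(u)\big)-f(y+u)
\]
belong to $\gp$, as functions of $y$. Substituting $y=\pi(x)$ and $u=r(x)$, we obtain $h(x+\eta(x))-f(x)\equiv0$.
\end{proof}

\section{Approximation modulo an ideal}\label{core}

We keep the germ $f$ fixed.

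\begin{defn}\label{good}
An ideal $\ga\subseteq O$ is called {\bf good} if there is a neighborhood $B$ of $0\in\R^n$ with the following property. Suppose we are given
\begin{itemize}
\item[--] an open set $\Omega\subseteq B$, an analytic manifold $N$ and an analytic map $g:N\to\R^p$,
\item[--] a $\Ci$ diffeomorphism $\tau:\Omega\to N$ with $g\circ\tau=f$,
\item[--] a closed and discrete set $A\subseteq\Omega$ and a function $\nu:A\to\N$.
\end{itemize}
Then $\tau$ can be approximated by analytic diffeomorphisms $\sigma:\Omega\to N$ such that $g\circ\sigma-f$ belongs to $\ga$ and $\sigma$ has the same $\nu(a)$-jet as $\tau$ at each $a\in A$.
\end{defn}

The set $\Omega$ is arbitrary, and the approximation is in the Whitney topology of $\Omega$. This will be essential in Section \ref{glue}.

\begin{thm}\label{main}
Every ideal of $O$, in particular the zero ideal, is good.
\end{thm}

\begin{proof}
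First let $\ga=O$. By (W) we may assume that $N=\Omega$. Theorem B gives an analytic map $\sigma_0:\Omega\to\R^n$ with the prescribed jets. Then $\tau-\sigma_0$ belongs to the $\Ci$ ideal generated by $\prod_{a\in A}\gm_a^{\nu(a)+1}$, and the claim follows from Lemma \ref{dense}.

Now let $\ga\ne O$. As $O$ is Noetherian, we may assume that all ideals whose radical is strictly larger than that of $\ga$ are good.

\smallskip
\emph{Step 1: choices which depend only on $f$ and $\ga$.}
Let $\gp$ be a minimal prime of $\ga$. Choose $k$ so large that Lemma \ref{orbit} applies and $\gp^{k+1}O_\gp\subseteq\ga O_\gp$. Choose $\delta\in O\setminus\gp$, divisible by $\delta_0$ and $\delta_1$, such that
\begin{equation}\label{delta}
\delta\,\gp^{k+1}\subseteq\ga\quad\text{and}\quad(\ga:\delta^2)=(\ga:\delta).
\end{equation}
The second condition is achieved by passing to a power of $\delta$. Put
\[
m=3k+2,\qquad\gb=\gp+(\delta^m),\qquad\ga_1=\big(\ga+(\delta^m)\big)^{k+2}.
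\]
Since $\delta\notin\gp$, the ideal $\ga_1$ is good.

Let $B$ be a neighborhood of $0$ as in Definition \ref{good} for $\ga_1$. We take it so small that, on a complex neighborhood of $B$, the lemmas of Section \ref{jets} apply, \eqref{delta} holds for the corresponding sheaves, and $\{\delta=0\}$ is nowhere dense in $\Sigma$. Let $\Omega,N,g,\tau,A,\nu$ be given.

\smallskip
\emph{Step 2: interpolation conditions.}
Let $A_0$ be as in Lemma \ref{test} for the sheaf $\gp$ on $\Omega$. Put $A_1=A\cup A_0$, and $\nu=0$ on $A_1\setminus A$. For each $a\in A_0\cap\Sigma$ and each irreducible component of the complex germ $(\Sigma,a)$, choose a holomorphic curve germ $\gamma$ in this component with $\gamma(0)=a$ and $\delta\circ\gamma\not\equiv0$. Then choose $\mu:A_1\to\N$ such that
\begin{equation}\label{mu}
\mu(a)\ge\nu(a)+k+1\quad\text{and}\quad\mu(a)>2\operatorname{ord}_0(\delta\circ\gamma)
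\end{equation}
for all these curves at $a$. By the Artin--Rees lemma, there are $\nu_1(a)\ge\mu(a)+k$ with
\begin{equation}\label{AR}
\gb_a\cap\gm_a^{\nu_1(a)-k}\subseteq\gm_a^{\mu(a)}\gb_a,\qquad a\in A_1.
\end{equation}
Set $\Cal N=\prod_{a\in A_1}\gm_a^{\mu(a)}$.

Since $\ga_1$ is good, there are analytic diffeomorphisms $\sigma$, arbitrarily close to $\tau$ and with the same $\nu_1(a)$-jet as $\tau$ at each $a\in A_1$, such that
\[
E:=h-f\ \text{ belongs to }\ \ga_1,\qquad\text{where }h:=g\circ\sigma .
\]
We shall correct $\sigma$ by a displacement which tends to $0$ as $\sigma$ tends to $\tau$. Note that all objects chosen before $\sigma$ are independent of it.

\smallskip
\emph{Step 3: solution of $\rho$ equations.}
For $|\alpha|\le k+1$, the derivative $\partial^\alpha E$ belongs to $\ga+(\delta^m)\subseteq\gb$, and to $\gm_a^{\nu_1(a)-k}$ at each $a\in A_1$. By \eqref{AR} it belongs to $\Cal N\gb$. Moreover, $E\to0$ as $\sigma\to\tau$. So Lemma \ref{div}, applied to the row formed by $\delta^m$ and generators of $\gp$, gives
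\[
\partial^\alpha E\equiv\delta^me_\alpha\mod\gp ,
\]
with analytic maps $e_\alpha$ which belong to $\Cal N$ and tend to $0$.

The entries of $\Phi_h(x,0)$ and of $L_h-L_f$ are constant multiples of components of these derivatives. Hence
\[
\Phi'_h(x,0)\equiv\delta^mb\quad\text{and}\quad L'_h-L'_f\equiv\delta^mS\mod\gp ,
\]
where $b$ and $S$ are analytic, belong to $\Cal N$ and tend to $0$. For $w\in V'$ put
\[
\Xi(x,w)=w+\Lambda b+\delta^{m-1}\Lambda Sw+\delta^{m-2}\Lambda\,Q'_h(x,\delta^{m-1}w)(w,w).
\]
By \eqref{taylor} and \eqref{cramer},
\begin{equation}\label{xi}
\Lambda\,\Phi'_h(x,\delta^{m-1}w)\equiv\delta^m\,\Xi(x,w)\mod\gp .
\end{equation}

For $h=f$, $b=0$ and $S=0$, we have $\Xi(x,0)=0$ and $\partial_w\Xi(x,0)=\id$ for all $x\in\Omega$. Apply the implicit function theorem with parameters on the members of a locally finite covering of $\Omega$ by compact sets. It shows that, for $\sigma$ close to $\tau$, the equation $\Xi(x,w)=0$ has a unique small solution $w(x)$. This solution is real, analytic on $\Omega$, and tends to $0$ as $\sigma\to\tau$. The equation has the form $T(x,w)w=-\Lambda b$, with $T$ invertible along the solution, so $w$ belongs to $\Cal N$.

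Put $v=\delta^{m-1}w$. By \eqref{xi},
\begin{equation}\label{partial}
\Phi'_h(x,v(x))=0\quad\text{for all }x\in\Sigma\text{ near }\Omega\text{ with }\delta(x)\ne0 .
\end{equation}

\smallskip
\emph{Step 4: the remaining equations.}
We claim that $\Psi(x):=\Phi_h(x,v(x))$ belongs to $\gp$. By the choice of $A_0$, it suffices to show that $\Psi$ vanishes on the germ $(\Sigma,a)$ for each $a\in A_0\cap\Sigma$.

The Taylor series of $\tau$ at $a$ is a formal solution of $g(y)=f(x)$. By (A), there is an analytic germ $\sigma_a$ with $g\circ\sigma_a=f$ which has the same $\nu_1(a)$-jet as $\tau$, and hence as $\sigma$. Then $\theta=\sigma_a^{-1}\circ\sigma$ satisfies $h=f\circ\theta$, and $\theta-\id$ belongs to $\gm_a^{\nu_1(a)+1}$. For complex $x$ near $a$ define
\[
s(x)=\big[\theta\big(x+u+v(x)(u)\big)-x-u\big]_k\in V .
\]
Then $\Psi(x)=\Phi_f(x,s(x))$. Since $v$ belongs to $\gm_a^{\mu(a)}$ and $\nu_1(a)\ge\mu(a)+k$, we have $s(x)=O(|x-a|^{\mu(a)})$.

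Let $\Gamma$ be a component of $(\Sigma,a)$, and $\gamma$ the curve chosen in it. By \eqref{mu}, the inequality $|s(x)|<c|\delta(x)|^2$ holds at $x=\gamma(t)$ for all small $t\ne0$. So it holds on nonempty open subsets of $\Gamma$ arbitrarily near to $a$. On these sets $\Psi=0$, by \eqref{partial} and Lemma \ref{basin}. As $\Gamma$ is irreducible, $\Psi$ vanishes on $\Gamma$. This proves the claim.

\smallskip
\emph{Step 5: conclusion.}
Since $m-1=3k+1$, Lemma \ref{realize} applies. Put
\[
\eta=\delta\,Dw,\qquad\widetilde\sigma=\sigma\circ(\id+\eta),\qquad\widetilde E=g\circ\widetilde\sigma-f .
\]
As $\sigma\to\tau$, we have $\eta\to0$. So $\widetilde\sigma$ is an analytic diffeomorphism which tends to $\tau$. At $a\in A$, the map $\eta$ belongs to $\gm_a^{\mu(a)-k}\subseteq\gm_a^{\nu(a)+1}$. Hence $\widetilde\sigma$ has the prescribed jets.

It remains to show that $\widetilde E$ belongs to $\ga$. At each complex point near $\Omega$ with $\delta\ne0$, the map $\widetilde E$ belongs to $\gp^{k+1}$. On $\Sigma$ this is Lemma \ref{realize}, and outside $\Sigma$ it is trivial. By \eqref{delta}, $\widetilde E$ belongs to $\ga$ at these points. So, by the Nullstellensatz, at each point of $\Omega$ there is $j$ such that $\delta^j\widetilde E$ belongs to $\ga$.

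On the other hand, $\eta$ is divisible by $\delta$, so $\widetilde E\equiv E$ modulo $\delta$. Hence locally $\widetilde E=E_1+\delta E_2$ with $E_1$ in $\ga$. Then $\delta^{j+1}E_2$ belongs to $\ga$, and by \eqref{delta} so does $\delta E_2$.
\end{proof}

\section{Reduction of pairs to maps}

\begin{prop}\label{pairs}
Let $(f,\Cal I)$ be an analytic pair near $0\in\R^n$. Then there is an open neighborhood $B$ of $0$ such that, for each open $\Omega\subseteq B$, every equivalence $\tau$ from $(f,\Cal I)\vert_\Omega$ to an analytic pair $(g,\Cal J)$ on an analytic manifold $N$ can be approximated by analytic equivalences.
\end{prop}

\begin{proof}
Let $F=(F_1,\dots,F_q)$ be analytic generators of $\Cal I$ near $0$. For $\xi,\zeta\in\R^q$ put
\[
\widehat f(x,\xi,\zeta)=\big(f(x),\ \xi\cdot F(x),\ \xi\cdot\zeta\big).
\]
Let $B\times B'$ be a neighborhood of $0\in\R^n\times\R^{2q}$ as in Definition \ref{good}, for the germ $\widehat f$ and the zero ideal.

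Let $\Omega$ and $\tau$ be given. By Lemma \ref{dense}, there is an analytic map $G:N\to\R^q$ which belongs to $\Cal J$ and is close to $F\circ\tau^{-1}$. By Lemma \ref{div}, then $G\circ\tau=UF$ with a $\Ci$ matrix $U$ close to the unit matrix. In particular $U$ is invertible, and $G$ generates $\Cal J$. Put
\begin{align*}
\widehat g(y,\xi,\zeta)&=\big(g(y),\ \xi\cdot G(y),\ \xi\cdot\zeta\big),\\
\widehat\tau(x,\xi,\zeta)&=\big(\tau(x),\ (U(x)^T)^{-1}\xi,\ U(x)\zeta\big).
\end{align*}
Then $\widehat\tau$ is a diffeomorphism from $\Omega\times B'$ onto an open subset of $N\times\R^{2q}$, and $\widehat g\circ\widehat\tau=\widehat f$. By Theorem \ref{main}, there is an analytic diffeomorphism $\widehat\sigma=(\sigma_1,\sigma_2,\sigma_3)$ close to $\widehat\tau$ with $\widehat g\circ\widehat\sigma=\widehat f$.

The map $\widehat\sigma$ preserves the function $\xi\cdot\zeta$, whose critical set is $\{\xi=\zeta=0\}$. Hence $\widehat\sigma(x,0,0)=(\sigma(x),0,0)$, where $\sigma:\Omega\to N$ is an analytic diffeomorphism close to $\tau$ with $g\circ\sigma=f$. Differentiating $\sigma_2\cdot(G\circ\sigma_1)=\xi\cdot F$ with respect to $\xi$ at $\xi=\zeta=0$, we get
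\[
\big(\partial_\xi\sigma_2(x,0,0)\big)^T\,G(\sigma(x))=F(x).
\]
The matrix on the left is close to $U^{-1}$, and therefore invertible. So $\sigma^*\Cal J=\Cal I$.
\end{proof}

\section{Extension of analytic structures and proof of Theorem \ref{exist}}\label{glue}

We now glue charts in the way that is usual for manifolds, with Proposition \ref{pairs} in place of Whitney's approximation theorem.

\begin{thm}\label{extend}
Let $(f,\Cal I)$ be a locally analytic pair on a $\Ci$ manifold $M$, and let $M_0\subseteq M$ be open (possibly empty). Then every analytic structure on $M_0$ for which $(f,\Cal I)\vert_{M_0}$ is analytic extends to an analytic structure on $M$ for which $(f,\Cal I)$ is analytic.
\end{thm}

\begin{proof}
Cover $M$ by countably many charts, each of which is a bounded set $B$ as in Proposition \ref{pairs}. It suffices to extend the structure from $M_0$ to $M_0\cup B$ for one such chart. Indeed, we can then add the charts one after the other, never changing what is already defined.

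Let $\Omega=M_0\cap B$, regarded as an open subset of $\R^n$. Let $N$ be the same set with the analytic structure of $M_0$. The identity $\Omega\to N$ is an equivalence of analytic pairs. With $d(x)=\operatorname{dist}(x,\R^n\setminus\Omega)$, Proposition \ref{pairs} gives an analytic equivalence $\sigma:\Omega\to N$ such that, in the coordinates of $B$,
\[
|\partial^\alpha(\sigma-\id)(x)|\le d(x)^2\quad\text{whenever}\quad|\alpha|\le1/d(x).
\]
Extend $\sigma$ by the identity to $B\setminus\Omega$. We obtain a $\Ci$ diffeomorphism of $B$, again denoted by $\sigma$, whose Taylor series at each point of $B\setminus\Omega$ is that of the identity.

Clearly $f\circ\sigma=f$. Let $F$ be the analytic generators of $\Cal I$ on $B$. At each point of $B$, the Taylor series of $F\circ\sigma$ and of $F\circ\sigma^{-1}$ belong to the ideal generated by those of $F$. By (M), it follows that $\sigma^*\Cal I=\Cal I$.

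Now give $B$ the analytic structure obtained by transporting the standard one by $\sigma$. The pair $(f,\Cal I)\vert_B$ is analytic for it, and on $\Omega$ it coincides with the structure of $M_0$.
\end{proof}

\emph{Proof of Theorem \ref{exist}.} By Theorem \ref{extend} with $M_0=\emptyset$, there is a second analytic structure on $M$ for which $(f,\Cal I)$ is analytic. By (W), the identity can be approximated by analytic diffeomorphisms $\varphi$ from the given structure to the second one. \qed

\section{Proof of Theorem \ref{unique} and of Corollary \ref{spaces}}

\emph{Proof of Theorem \ref{unique}.} We identify the two manifolds by the given equivalence. Then we have one pair $(f,\Cal I)$ on a $\Ci$ manifold $M$, which is analytic for two analytic structures $\Cal A_0$ and $\Cal A_1$. We must approximate the identity by analytic equivalences from $\Cal A_0$ to $\Cal A_1$.

Let $t$ be the second coordinate on $M\times\R$, and denote the pull-backs of $f$ and $\Cal I$ by the same letters. The pair $((f,t),\Cal I)$ is locally analytic. On $\{t<1/3\}$ take the product structure defined by $\Cal A_0$, and on $\{t>2/3\}$ the one defined by $\Cal A_1$. By Theorem \ref{extend}, these extend to an analytic structure on $M\times\R$ for which $((f,t),\Cal I)$ is analytic.

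With respect to this structure, let $\Cal F$ be the sheaf of analytic vector fields $X$ with $Xf=0$ and $X\Cal I\subseteq\Cal I$. If $F$ is a column of local analytic generators of $\Cal I$, these conditions form the analytic linear system
\[
Xf=0,\qquad XF=CF
\]
for $X$ and an auxiliary matrix $C$. Hence $\Cal F$ is coherent. The $\Ci$ vector field $\partial/\partial t$ solves this system with a $\Ci$ matrix $C$. So, by flatness, it is a section of $\Ci\!\cdot\Cal F$.

By Lemma \ref{dense} there is a global section $X$ of $\Cal F$ close to $\partial/\partial t$. Dividing it by the analytic function $Xt$, we may assume that $Xt=1$. If the approximation is good enough, the flow of $X$ carries $M\times\{0\}$ onto $M\times\{1\}$, by a diffeomorphism as close to the identity as we wish. This diffeomorphism is analytic from $\Cal A_0$ to $\Cal A_1$, and it preserves $f$. It also preserves $\Cal I$, because $XF=CF$ is a linear differential equation for $F$ along the trajectories. \qed

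\medskip
Let $X\subseteq\R^m$ and $Y\subseteq\R^l$ be closed analytic subspaces. Let $\Cal I$ and $\Cal J$ be the $\Ci$ ideals generated by their defining coherent ideals. That $X$ and $Y$ are \emph{$\Ci$ diffeomorphic} means that there are $\Ci$ maps $\varphi:\R^m\to\R^l$ and $\psi:\R^l\to\R^m$ with
\[
\varphi^*\Cal J\subseteq\Cal I,\quad\psi^*\Cal I\subseteq\Cal J,\quad
\psi\circ\varphi\equiv\id\bmod\Cal I,\quad\varphi\circ\psi\equiv\id\bmod\Cal J .
\]
If $X$ is a coherent analytic set with its reduced structure, then $\Cal I$ consists of all $\Ci$ functions vanishing on $X$ \cite[Ch. VI, Theorem 3.10]{Ma}. So for such sets this is the usual notion.

\medskip
\emph{Proof of Corollary \ref{spaces}.} (i) By Hadamard's lemma, on $\R^m\times\R^l$ we have the equality of ideals
\[
\big(\Cal I,\ y-\varphi(x)\big)=\big(\Cal J,\ x-\psi(y)\big).
\]
Hence $(x,y)\mapsto(x,y+\varphi(x))$, followed by $(x,y)\mapsto(x-\psi(y),y)$, is a diffeomorphism which carries the subspace $X\times\{0\}$ to the subspace $\{0\}\times Y$. By Theorem \ref{unique}, an analytic diffeomorphism does the same.

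(ii) Let $\Cal I$ be the ideal of all $\Ci$ functions vanishing on $X$. By the theorem of Malgrange just quoted, $(0,\Cal I)$ is locally analytic. Choose $\varphi$ as in Theorem \ref{exist}. Then $\varphi^{-1}(X)$ is analytic, and its full ideal sheaf $\varphi^*\Cal I\cap\Cal O$ is coherent. \qed

\section{Global counterexamples}

The following example is modelled on the global counterexample in \cite{L}. Let $k\ge1$, let $d$ be an odd integer with $2d-5\ge k$, and set
\[
M=(\R/\pi\Z)\times\R^3,\qquad\ell(t,x)=x_1\cos t+x_2\sin t,
\]
\[
f=|x|^4+x_1^{2d},\qquad g=|x|^4+\ell^{2d}.
\]
Both $f$ and $g$ are well-defined analytic functions on $M$.

\begin{thm}\label{counter}
The functions $f$ and $g$ are

{\em (a)} analytically right equivalent over each proper open arc of $\R/\pi\Z$,

{\em (b)} $\Cal C^k$ right equivalent on $M$,

{\em (c)} not $\Ci$ right equivalent on $M$.
\end{thm}

\begin{proof}
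For (a), rotate $(x_1,x_2)$ by the angle $t$.

The function $\ell^{2d}/|x|^4$ is homogeneous of degree $2d-4$ in $x$ and smooth for $x\neq0$. Hence it is of class $\Cal C^k$, and
\[
(t,x)\longmapsto\big(t,\ (1+\ell^{2d}/|x|^4)^{1/4}\,x\big)
\]
is a $\Cal C^k$ diffeomorphism of $M$. It transforms $|x|^4$ into $g$. The same argument applies to $f$, which proves (b).

Assume that (c) is false. By Theorem \ref{unique}, then $g=f\circ\sigma$ with an analytic diffeomorphism $\sigma$. On the covering $\R\times\R^3$ we obtain
\[
g=P\overline P=Q\overline Q,\quad\text{where}\quad P=|x|^2+i\ell^d,\quad Q=(|x|^2+ix_1^d)\circ\sigma .
\]
Consider the factorial ring of complex valued analytic germs at a point $(t,0)$. The initial form of $P$ is $|x|^2$, which is irreducible over $\C$ and does not divide the initial form of $\ell^d$. So $P$ and $\overline P$ are irreducible and not associated. Since $Q$ and $\overline Q$ vanish at $(t,0)$, the germ $Q$ is associated to exactly one of $P$ and $\overline P$.

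Both alternatives are open conditions on $t$, so the same one holds for all $t\in\R$. This is impossible, because $Q(t+\pi,x)=Q(t,x)$, whereas $P(t+\pi,x)=\overline{P(t,x)}$.
\end{proof}

\begin{rem}\label{noartin}
The proof of Theorem \ref{main} depends on the stabilizers through Lemma \ref{orbit}, and some such input is necessary. The analytic system
\[
y_1y_2=0,\qquad y_1=1+xy_3,\qquad y_2=1+(x-1)y_4
\]
has $\Ci$ solutions on $\R$: take $y_1$ and $y_2$ with disjoint supports and $y_1(0)=y_2(1)=1$. By the identity theorem, it has no analytic solution on $\R$.
\end{rem}

\end{document}
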